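\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\calm{\mathcal{M}}
\def\calb{\mathcal{B}}
\def\calp{\mathcal{P}}
\def\calu{\mathcal{U}}
\def\frg{\mathfrak{g}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Herm}{\operatorname{Herm}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Twisted doubles, instantons, and $\Z/2$-homology balls]
{Twisted doubles, higher rank instantons, and $\Z/2$-homology balls}
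\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the map from the integer homology cobordism group to the $\Z/2$ homology cobordism group is not injective, and that its kernel has infinite rank. The obstruction comes from $U(n)$ instantons, with $n$ large, on 4-manifolds with cylindrical ends.
\end{abstract}
\maketitle

\setcounter{tocdepth}{3}
\tableofcontents

\section{Introduction}

Arguments which prevent a homology 3-sphere from bounding a homology ball tend to prove more than is asked of them. Furuta \cite{Furuta} and Fintushel and Stern \cite{FSpseudo,FS} showed that the homology cobordism group $\Theta^3_\Z$ has infinite rank, and the same method works in the $\Z/2$ homology cobordism group $\Theta^3_{\Z/2}$; see Hedden and Kirk \cite{HK}. One would like to know what is lost under the natural maps
$$\Theta^3_\Z\longrightarrow\Theta^3_{\Z/2}\longrightarrow\Theta^3_\Q .$$
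For the composite there is a classical example.

\medskip

\noindent{\bf Theorem} ({\bf Fintushel-Stern} \cite{FSball}){\bf .} {\em The Brieskorn sphere $\Sigma(2,3,7)$, which has Rokhlin invariant one, bounds a rational homology ball.}

\medskip

Akbulut and Larson \cite{AL} and Simone \cite{Simone}, among others, found further nonzero elements in the kernel of the composite; the survey \cite{Savk} describes this work. But a class detected by the Rokhlin invariant survives in $\Theta^3_{\Z/2}$. So does a class detected by the $Pin(2)$-equivariant or involutive local equivalence invariants \cite{Manolescu,DHST}, or by the instanton invariants $h$, $\Gamma$ and $r_s$ of \cite{Froyshov,Daemi,NST}. To our knowledge it has remained open whether the first of the two maps is injective. We show that it is not.

\medskip

\noindent{\bf Theorem 1.} {\em There are integer homology 3-spheres $Y_1,Y_2,\cdots$, linearly independent in $\Theta^3_\Z$, each of which bounds a smooth rational homology ball $W$ with $H_1(W;\Z)\cong H_2(W;\Z)\cong\Z/3$. In particular, the kernel of $\Theta^3_\Z\to\Theta^3_{\Z/2}$ contains a subgroup isomorphic to $\Z^\infty$.}

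\medskip

The balls $W$ are spin, and are $\Z/p$ homology balls for every prime $p\ne3$. Hence none of the invariants just listed distinguishes any linear combination of the $Y_j$ from $S^3$.

The rational balls are easy to describe. Glue a 3-manifold with boundary of genus four to its mirror image by a free diffeomorphism of order three. If the result is a homology sphere, it bounds such a $W$ (Proposition \ref{ball}). This is an odd order counterpart of Kawauchi's construction for amphicheiral knots \cite{Kawauchi}.

The obstruction starts from the principle that instantons force flat connections to extend over definite cobordisms. This goes back to Taubes \cite{Taubes} and to \cite{Furuta,FS}; it was developed in \cite{Daemi,NST}, and was recently used by Mares, Nozaki and Taniguchi \cite{MNT} to show that graph manifolds do not generate $\Theta^3_\Z$. We need a version for families, in arbitrary rank. Section \ref{gauge} shows that the flat $U(2k)$ connections on certain cobordisms carry a cycle of degree $\pm1$ over a manifold of flat connections on the outgoing boundary.

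Section \ref{words} constructs a group whose $SU(200)$ representations carry only cycles of degree divisible by three. Its relations make a matrix $t$ the product of three matrices, and store some entries of each factor in the eigenvalues of $t$. The factors are thereby forced to agree in part, and this singles out a cube root of an eigenvalue of $t$ which has non-trivial monodromy. The large rank provides the room to store these entries; we have not tried to minimize it. (The use of degrees to study equations in unitary groups is due to Gerstenhaber and Rothaus \cite{GR}.) Section \ref{examples} realizes the group by a definite 4-manifold with a twisted double in its boundary, and proves Theorem 1.

The relations come from an approximation argument, so the $Y_j$ are not explicit. The prime three enters through an Euler characteristic calculation, and we do not know whether other odd primes can take its place. Manifolds are smooth and oriented, and homology has integer coefficients.

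\section{Flat connections on definite cobordisms}\label{gauge}

\subsection{The instanton of least charge}

We use adapted bundles, the Pontryagin charge, and cylindrical end moduli spaces as in \cite[Section 2]{HK}. The compactness, gluing and orientation theory that we need for $SU(2)$ and $SO(3)$ is that of \cite[Chapters 4, 5 and 7]{donald1} and \cite{MMR}. As usual, irreducible moduli spaces are made regular by holonomy perturbations; those on the ends are taken to vanish near the flat connections. The perturbations are small enough that moduli spaces of negative charge remain empty, and those of charge zero remain close to the flat connections. All charges will be less than $4$, so there is no bubbling.

Fix a prime $q\ge11$ with $q\equiv5$ mod $6$, and put
$$\Sigma=\Sigma(2,3,q),\qquad\Gamma=\pi_1(\Sigma),\qquad\kappa=\tfrac1{6q}.$$
Every flat $SU(2)$ connection on $\Sigma$ is non-degenerate \cite{FS}, and all but the trivial connection $\theta$ are irreducible.

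Let $X$ be the truncated mapping cylinder of the Seifert fibration. We recall the following from \cite[Section 3]{HK}. The manifold $X$ is negative definite, and its boundary consists of $\Sigma$ and lens spaces of orders $2$, $3$ and $q$. Its fundamental group is the $(2,3,q)$ triangle group. It carries an $SO(2)$ bundle $L$ with $e(L)\cdot e(L)=-\kappa$, whose flat limits on the lens spaces are faithful. The moduli space of instantons on $L\oplus\R$ is a 1-manifold with exactly one boundary point, the reducible, and no charge can escape along the lens space ends.

\begin{lemma}\label{least}
The charge of any connection on $\R\times\Sigma$ with flat limits is a multiple of $\kappa$. There is a representation $\alpha:\Gamma\to SU(2)$, with dense image, such that a connection of charge $\kappa$ must run from $\alpha$ to $\theta$. The instantons of this charge form a finite set modulo translation, and their signed count $\delta$ is odd.
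\end{lemma}

\begin{proof}
Let $\beta$ be irreducible. Its adjoint representation extends over $X$, and takes the three generators of the triangle group to non-trivial rotations. So there is an integer $m$, prime to $6q$, such that this extension agrees with $L^{\otimes m}\oplus\R$ on the lens spaces. Modulo $\Z$ the charge depends only on the flat limits. Hence a connection on $\R\times\Sigma$ from $\beta$ to $\theta$ has charge $m^2\kappa$ mod $\Z$. This proves the first assertion.

Since $m^2\equiv1$ mod $3$, a connection of charge $\kappa$ must run from an irreducible $\beta$ to $\theta$. Then $m\equiv\pm1$ mod $q$, which determines the angles of the three rotations. A spherical triangle is determined by its angles, so there is at most one such $\beta$; call it $\alpha$. Its image in $SO(3)$ is perfect and has an element of order $q>5$, and so is dense.

The moduli space of $L\oplus\R$ has an odd number of ends. Each is obtained by gluing a solution of charge zero on $X$ to a member of a one-dimensional moduli space of charge $\kappa$ on $\R\times\Sigma$. Thus $\alpha$ exists and $\delta$ is odd.
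\end{proof}

\subsection{The degree of the flat moduli space}\label{degree}

For a homology sphere $T$, let $\mu(T)>0$ be the least positive charge of a connection on $\R\times T$ with flat limits, at least one of which is trivial. This is the smaller of the invariants of $(T,\theta)$ and $(-T,\theta)$ defined in \cite[Definition 2.7]{HK}. The following assumption is in force for the rest of this section.

\medskip
\begin{center}
{\it $U$ is a compact, connected, negative definite 4-manifold with $H_1(U)=0$ and $\partial U=-\Sigma_1\sqcup-\Sigma_2\sqcup\Sigma_3\sqcup\Sigma_4\sqcup T_1\sqcup\cdots\sqcup T_r$. The $\Sigma_i$ are copies of $\Sigma$, and the $T_i$ are integer homology spheres with $\mu(T_i)>\kappa$.}
\end{center}
\medskip

All connections will have trivial limit on the $T_i$. Fix a base point in $U$ and paths from it to the $\Sigma_i$. Put $\Pi=\Gamma*\Gamma$. Let $C_k\subset\Hom(\Pi,U(2k))$ consist of the representations conjugate to $\alpha^{\oplus k}$ on each factor. Thus $C_k=(U(2k)/U(k))^2$ is a closed connected orientable manifold of dimension $6k^2$. Write $[C_k]$ for a generator of its top cohomology.

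Let $R_k\subset\Hom(\pi_1U,U(2k))$ be the compact set of representations which are conjugate to $\alpha^{\oplus k}$ on each $\Sigma_i$ and trivial on each $T_i$. Restriction to $\Sigma_3$ and $\Sigma_4$ defines a map
$$\res:R_k\to C_k .$$

Take the adapted $U(2k)$ bundle with these limits, with $c_1=0$, and with charge zero. Let $\calb_k$ be its weighted Sobolev space of connections, modulo the gauge transformations which are trivial at the base point and converge on each end to the stabilizer of the limit. This is a connected Hilbert manifold, and $F^+$ is a Fredholm section of a Hilbert bundle over it with zero set $R_k$.

The Atiyah-Patodi-Singer calculation of \cite[Proposition 2.6]{HK}, applied to the adjoint bundle of rank $4k^2$, shows that this section has index
$$4k^2-4k^2(1+b^+(U))+\tfrac12\sum_{i=1}^4(4k^2-h_i-\rho_i)=6k^2=\dim C_k.$$
Here the first term accounts for the framing, $h_i=\dim U(k)$, and the $\rho$ invariants cancel in pairs.

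The determinant line is orientable. Indeed, the stabilizers of the limits are connected, so a loop in $\calb_k$ is represented by a gauge transformation which is trivial on the ends. Capping off the ends and applying excision reduces the claim to unitary bundles on closed 4-manifolds, where it is due to Donaldson \cite[Section 3]{donaldO}.

Choose a finite dimensional vector space $E$, and a map $\phi$ from the trivial bundle with fiber $E$ to the Hilbert bundle, such that $F^+(A)+\phi_A(e)$ is transverse to zero along $R_k\times0$. Near $R_k\times0$ its zero set is an oriented manifold $N$ of dimension $\dim E+\dim C_k$. The projection $\psi:N\to E$ has $\psi^{-1}(0)=R_k$. After shrinking $N$ we may extend $\res$ over it.

\begin{definition}
Let $d_k$ be the degree of $(\psi,\res):N\to E\times C_k$ at a point of $0\times C_k$.
\end{definition}

This is the usual finite dimensional description of the Euler class of a Fredholm section. Up to sign it is independent of the choices, and it is the degree over $C_k$ of the zero set of any small transverse perturbation of $F^+$. Since $N$ may be taken to be an arbitrarily small neighborhood of $R_k$, we have the implication
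\begin{equation}\label{divides}
\res^*[C_k]\in3\check H^*(R_k)\ \Longrightarrow\ 3\mid d_k ,
\end{equation}
where $\check H^*$ is \v Cech cohomology.

\subsection{Calculation of the degree}

Call a representation $\pi_1U\to SU(2)$ {\em crossed} if its restrictions to $\Sigma_1,\Sigma_2,\Sigma_3,\Sigma_4$ are conjugate to $\alpha,\theta,\theta,\alpha$ respectively.

\begin{theorem}\label{degreeone}
If $U$ has no crossed representation, then $d_k=\pm1$ for all $k$.
\end{theorem}

\begin{proof}
Suppose first that $k=1$. The argument here adapts the standard analysis of instantons with a trivial limit \cite[Chapter 7]{donald1}, \cite{Froyshov}. Since $H_1(U)=0=b^+(U)$, the equation for the determinant connection has a single regular solution, and we may work with $SU(2)$.

Write $\calm(\beta_1,\beta_2;\beta_3,\beta_4)$ for the perturbed, unframed moduli space with limit $\beta_i\in\{\alpha,\theta\}$ on $\Sigma_i$. The charge is taken to be $0$ if $\alpha$ occurs equally often on the two sides of the semicolon, and $\kappa$ if it occurs once more on the left. The spaces of charge zero are compact. Those with one $\alpha$ on each side are finite sets, and $\calm_0=\calm(\alpha,\alpha;\alpha,\alpha)$ is a closed 3-manifold. By hypothesis
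$$\calm(\alpha,\theta;\theta,\alpha)=\emptyset .$$
The space $\calm(\theta,\theta;\theta,\theta)$ has formal dimension $-3$. It consists of the trivial connection, which is unobstructed.

By Lemma \ref{least} and the assumption on the $T_i$, a sequence of charge $\kappa$ can diverge in only one way. An instanton from $\alpha$ to $\theta$ slides off along one of the $\Sigma_i$, leaving a solution of charge zero on $U$. For the 1-manifold $\calm(\alpha,\theta;\theta,\theta)$ this happens along $\Sigma_1$, leaving the trivial connection, or along $\Sigma_3$. Counting ends gives $\delta\pm\delta\cdot\#\calm(\alpha,\theta;\alpha,\theta)=0$. Since $\delta\ne0$,
\begin{equation}\label{countone}
\#\calm(\alpha,\theta;\alpha,\theta)=\pm1 .
\end{equation}

When the limits on $\Sigma_i$ and $\Sigma_j$ are both $\alpha$, parallel transport along the chosen paths defines a map $h_{ij}$ from the moduli space to $SO(3)$. Consider $h_{23}$ on the 4-manifold $\calm(\alpha,\alpha;\alpha,\theta)$. After truncating the ends, the boundary consists of the following spaces, each taken $\pm\delta$ times:
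$$SO(3)\times\calm(\theta,\alpha;\alpha,\theta),\qquad SO(3)\times\calm(\alpha,\theta;\alpha,\theta),\qquad\calm_0 .$$
The $SO(3)$ factors are the gluing parameters along $\Sigma_1$ and $\Sigma_2$ respectively. Up to homotopy, $h_{23}$ is constant on the first of these factors and is a translation (or its inverse) on the second. The total degree on the boundary is zero. Hence (\ref{countone}) gives $\deg(h_{23}|_{\calm_0})=\pm1$.

Now apply the same argument to $h_{24}$ on $\calm(\alpha,\alpha;\theta,\alpha)$. This time the second piece is empty, and so $\deg(h_{24}|_{\calm_0})=0$. Degrees of maps to $SO(3)$ add under pointwise multiplication. Thus $h_{34}=h_{24}h_{23}^{-1}$ has degree $\pm1$ on $\calm_0$. This map is the quotient by $SO(3)$ of the map from the framed moduli space to $C_1=SO(3)\times SO(3)$. Therefore $d_1=\pm1$.

For $k>1$, let $S^1\subset U(2k)$ be the scalars of the first summand of $\C^2\oplus\C^{2k-2}$. It acts on $\calb_k$ by changing the framing, and on $C_k$ by conjugation. These actions are semifree. The fixed set of $C_k$ is $C_1\times C_{k-1}$. Since $H^2(U)$ is torsion free, the only component of the fixed set of $\calb_k$ which can meet $R_k$ is $\calb_1\times\calb_{k-1}$. Along it the Hilbert bundle has weights $0$ and $\pm1$, and $F^+$ is the product of the sections for the two factors.

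Choose $E$, $\phi$ and the extension of $\res$ equivariantly, with $E$ a sum of representations of weights $0$ and $1$. Then the action on $N$ is semifree, and $N^{S^1}$ is a finite dimensional model for the product section. Orient it using its complex normal bundle. Along the connected space $\calb_1\times\calb_{k-1}$ the normal part of the linearization is complex linear, so this orientation agrees with the product orientation up to one overall sign. Hence
$$(\psi,\res):N^{S^1}\to E^{S^1}\times C_1\times C_{k-1}$$
has degree $\pm d_1d_{k-1}$. Its source and target have equal dimension, so they have the same complex codimension $c$ in $N$ and in $E\times C_k$.

Pull back the equivariant Thom class of a fixed point in $0\times C_k$, and apply the localization formula \cite{AB}. The integral over $N$ is $d_k$. Let $u$ generate $H^2_{S^1}(pt)$. The restriction to $N^{S^1}$ is $u^c$ times a compactly supported class of top degree with integral $\pm d_1d_{k-1}$. The equivariant Euler class of the normal bundle is $u^c+c_1u^{c-1}+\cdots$. Thus $d_k=\pm d_1d_{k-1}$, and the theorem follows by induction.
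\end{proof}

\section{A system of equations in $SU(200)$}\label{words}

\subsection{The equations}

From now on
$$k=100,\qquad n=200,\qquad G=SU(n),\qquad C=C_k .$$
Let $Z$ be the center of $G$ and $\frg$ its Lie algebra. Since $\Pi$ is perfect, $C\subset\Hom(\Pi,G)$. It is open and closed there, because $\alpha$ is non-degenerate. Regard $SU(2)$ as the subgroup $SU(2)\otimes1_k$ of $G$.

\begin{definition}
Let $u:\Hom(\Pi,G)\times G\to G$ and $v:\Hom(\Pi,G)\to G$ be continuous. For a point
$$(t,b_0,b_1,b_2,x_0,x_1,x_2)\in G^4\times\Hom(\Pi,G)^3,$$
put $b_3=tb_0t^{-1}$ and form the elements
\begin{equation}\label{system}
t\,b_{j+1}\,u(x_j,b_{j+1})^{-1}\quad\text{and}\quad b_j\,v(x_j)^{-1},\qquad j=0,1,2 .
\end{equation}
Let $S(u,v)$ be the compact set on which these elements equal $1$ for $j=0,1$, and commute with $x_2(\Pi)$ for $j=2$.
\end{definition}

Call a point {\em crossed} if all its entries take values in $SU(2)$, and the restrictions of $x_0$ and $x_2$ to the two factors of $\Pi$ are conjugate to $(\alpha,\theta)$ and $(\theta,\alpha)$ respectively. The crossed points form a closed set. Extend $[C]$ by zero over the other components of $\Hom(\Pi,G)$. Elements of $\Pi*\langle b\rangle$ and of $\Pi$, which we call {\em words}, define maps $u$ and $v$ by evaluation.

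\begin{theorem}\label{wordthm}
There are words $u\in\Pi*\langle b\rangle$ and $v\in\Pi$, with $b$ having exponent sum zero in $u$, such that
\begin{enumerate}
\item $S(u,v)$ has no crossed point, and
\item $x_2^*[C]$ is divisible by $3$ in $\check H^*(S(u,v))$.
\end{enumerate}
\end{theorem}

If a pair of continuous maps has these two properties, then so does a closed neighborhood of its solution set, by the continuity of \v Cech cohomology. Hence so does every uniformly close pair of maps. We will construct a model pair $(u_*,v_*)$ and approximate it by words.

\subsection{Approximation by words}

For $x\in C$ the image of each factor of $\Pi$ is dense in a conjugate of $SU(2)$. Thus $x$ determines two copies of $\mathfrak{su}(2)$ in $\frg$.

\begin{lemma}\label{generate}
For some $x\in C$ these two subalgebras generate $\frg$.
\end{lemma}

\begin{proof}
Write $\frg=(\mathfrak{su}(2)\otimes\Herm_k)\oplus(1\otimes\mathfrak{su}(k))$, and let $e_1,e_2,e_3\in\mathfrak{su}(2)$ be the imaginary quaternion units. A subalgebra containing $\mathfrak s=\mathfrak{su}(2)\otimes1$ is an $\mathfrak s$-module, and so has the form $(\mathfrak{su}(2)\otimes J)\oplus(1\otimes\mathfrak k)$. We have
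$$[e_1\otimes A,e_2\otimes B]=e_3\otimes(AB+BA),\qquad[e_1\otimes A,e_1\otimes B]=-1\otimes[A,B].$$
So $J$ is a unital Jordan algebra, and the subalgebra is $\frg$ if $J=\Herm_k$.

Let $B_1$ be diagonal with distinct real entries, let $B_2$ have all entries $1$, and let $B_3$ be Hermitian with all entries above the diagonal equal to $\sqrt{-1}$. These generate $\Herm_k$ as a unital Jordan algebra, and so does any nearby triple. Put $\xi=\sum e_c\otimes B_c$. For the subalgebra generated by $\mathfrak s$ and $\Ad(\exp s\xi)\mathfrak s$, the space $J$ contains matrices $B_c+O(s)$. Take $s$ small and nonzero.
\end{proof}

The condition in the lemma is open, and implies that $x$ has dense image. The group $\Aut(G)$, generated by $G/Z$ and complex conjugation, preserves $C$ and acts freely on the orbit of such an $x$. Choose a closed disk $O\subset C$ of such points which is a slice for this action. Thus $\Aut(G)\times O$ embeds in $C$ with codimension zero, and $\dim O=2k^2+1$. Put $K_0=O\times G/Z$.

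Call a map $f:K_0\to G$ {\em admissible} if it is homotopic to the constant $1$ through maps equal to $1$ on a fixed neighborhood of $\partial K_0$. Extend such an $f$ to $\Hom(\Pi,G)\times G$ by $\Aut(G)$-equivariance over $\Aut(G)\cdot O$, and by $1$ elsewhere. Let $\mathcal N$ be the normal closure of $\Pi$ in $\Pi*\langle b\rangle$.

\begin{prop}\label{approx}
The extension of an admissible map is a uniform limit of words in $\mathcal N$.
\end{prop}

\begin{proof}
Words in $\mathcal N$ are $\Aut(G)$-equivariant and depend only on $b$ modulo $Z$. So we need words which are close to $f$ on $K_0$, and close to $1$ on the compact set
$$K_1=\{(x,b)\ |\ x\notin\Aut(G)\cdot\operatorname{int}O\}.$$

We first show that the closure $\mathcal H$ of $\mathcal N$ in $\Map(K_0,G)$ contains every null-homotopic map. Let $\mathfrak L$ be the set of $\xi\in\Map(K_0,\frg)$ with $\exp(\R\xi)\subset\mathcal H$. By the Trotter product and commutator formulas it is a closed Lie subalgebra. It is invariant under conjugation by all words. Since $\alpha$ has dense image, $\mathfrak L$ contains the two copies of $\mathfrak{su}(2)$ determined by $x$. Hence evaluation at any point maps $\mathfrak L$ onto $\frg$.

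Evaluate $\mathfrak L$ at two points $(x,b)$ and $(x',b')$. The image is either $\frg\oplus\frg$ or the graph of an automorphism $\varphi$. In the second case, invariance gives $(x',b')=\varphi(x,b)$ modulo $Z$. As $\Pi$ is perfect and $O$ is a slice, the two points of $K_0$ then coincide. By Burnside's theorem, the associative algebra generated by $\operatorname{ad}\mathfrak L$ therefore maps onto $\End\frg\oplus\End\frg$ at any two distinct points.

There is a noncommutative polynomial without constant term whose values on $\End\frg$ are scalars, not all zero \cite{Formanek}. Applying it produces a family of real functions which separates the points of $K_0$, and multiplication by each of which preserves $\mathfrak L$. By the Stone-Weierstrass theorem $\mathfrak L$ is a module over all continuous functions. A partition of unity now gives $\mathfrak L=\Map(K_0,\frg)$, which proves the assertion about $\mathcal H$.

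To gain control on $K_1$ we use the contraction of commutators, as in \cite{Thom}. Put $\ell(g)=\|g-1\|$, in the operator norm. This function is subadditive and conjugation invariant, and $\ell([g,h])\le2\ell(g)\ell(h)$. For a compact set $K\subset K_1$, let $\Lambda(K,\epsilon)\subset\mathcal H$ be the closure of the set of words in $\mathcal N$ with $\ell\le\epsilon$ on $K$. It is invariant under conjugation by $\mathcal H$, and $\Lambda(K)=\bigcap_\epsilon\Lambda(K,\epsilon)$ is a closed subgroup.

For an open set $D\subset\operatorname{int}K_0$, let $B(D)$ consist of the maps $\exp\xi$ with $\|\xi\|\le1$ and $\xi$ compactly supported in $D$. Fix a non-central element $h_0=[\exp\xi_1,\exp\xi_2]\in G$ with $\|\xi_i\|\le1$. We claim that there are a constant $A$ and a neighborhood $\mathcal V$ of $h_0$, depending only on $h_0$, such that
\begin{equation}\label{spread}
h\in\Lambda(K,\epsilon)\text{ and }h(D)\subset\mathcal V\ \Longrightarrow\ B(D)\subset\Lambda(K,A\epsilon).
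\end{equation}

To see this, choose $c_1,\cdots,c_m\in G$ so that the subspaces $\Ad(c_i)(1-\Ad h_0)\frg$ span $\frg$. The map $(g_i)\mapsto\prod c_i[g_i,h]c_i^{-1}$ takes $(1,\cdots,1)$ to $1$ for every $h\in G$, and is a submersion there when $h=h_0$. By the implicit function theorem we can solve $\prod c_i[g_i,h]c_i^{-1}=y$ continuously for $h$ near $h_0$ and $y$ near $1$. The $g_i$ are near $1$, and equal $1$ when $y=1$. Apply this pointwise on $D$ to $y=\exp(\xi/M)$, for a fixed large $M$, and put $g_i=1$ off $D$. The maps $g_i$ and the constants $c_i$ lie in $\mathcal H$. This proves (\ref{spread}), with $A=2mM$.

If $\overline{D'}\subset D$, some commutator of two elements of $B(D)$ equals $h_0$ on $D'$. So (\ref{spread}) gives
\begin{align}
B(D)\subset\Lambda(K,\epsilon)&\ \Longrightarrow\ B(D')\subset\Lambda(K,2A\epsilon^2),\label{square}\\
B(D)\subset\Lambda(K)\cap\Lambda(K')&\ \Longrightarrow\ B(D')\subset\Lambda(K\cup K').\label{union}
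\end{align}

Let $(x,b)\in\operatorname{int}K_0$ and $(x',b')\in K_1$. The closure of the image of $\Pi$ under $(x,x')$ meets $G\times1$ in a normal subgroup. If this subgroup were central, the closure of $x'(\Pi)$ would map onto $G/Z$, and $x'$ would lie in $\Aut(G)\cdot x$. So it is all of $G\times1$. Hence some word takes values in $\mathcal V$ near $(x,b)$, and has $\ell<1/(4A^2)$ on a compact neighborhood $K$ of $(x',b')$ in $K_1$.

Apply (\ref{spread}), and then iterate (\ref{square}) along a decreasing sequence of open sets which all contain a fixed neighborhood $D$ of $(x,b)$. This gives $B(D)\subset\Lambda(K)$. By compactness of $K_1$ and (\ref{union}), every point of $\operatorname{int}K_0$ has a neighborhood $D$ with $B(D)\subset\Lambda(K_1)$. An admissible $f$ is a product of maps $\exp\xi$ with $\xi$ compactly supported in $\operatorname{int}K_0$. A partition of unity and the Trotter formula show that $f\in\Lambda(K_1)$, as required.
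\end{proof}

\subsection{Storing data in eigenvalues}\label{storing}

Let $\calu=\{g\in G\ |\ \ell(g)\le1/n\}$. Its translates by $Z$ are disjoint. Fix a circulant matrix $v_0\in G$ with distinct eigenvalues and $\ell(v_0)\le1/(3n)$.

Choose an increasing sequence $(\mu_l)_{l\in\Z}$ with $\mu_{l+n}=\mu_l+2\pi$ and $\mu_1+\cdots+\mu_n=0$. We require the gaps $\Delta_l=\mu_{l+1}-\mu_l$ to be less than $1/10$, and the ratios $\Delta_l/\Delta_{l'}$, for $l\ne l'$ in $\Z/n$, to be all different. Matrix indices are read modulo $n$.

The parameter space is
$$\calp=[\tfrac12,n+\tfrac12]\times\{\xi\ |\ \|\xi\|\le\tfrac12\min\Delta_l\},$$
where $\xi$ is a traceless Hermitian $2\times2$ matrix. It is convex and 4-dimensional. We write $p=(s,\xi)$, and put $p_*=(\tfrac12,0)$. If $1\le i\le n$ and $|s-i|\le\frac12$, call $\{i,i+1\}$ a {\em window} of $s$. Let $L_i\subset G$ consist of the matrices which are diagonal except for a $2\times2$ block in positions $i,i+1$. Choose a smooth function $\chi(s)\in[0,1]$ which vanishes exactly on $\Z+\frac12$ and equals $1$ near $\Z$.

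Suppose $|s-i|\le\frac12$ and $a\in L_i$ has block $A$. The {\em record} of $(s,a)$ is the triple
\begin{equation}\label{record}
\chi(s)A\text{ modulo }Z,\qquad\big((i+\tfrac12-s)a_{ii}+(s-i+\tfrac12)a_{i+1,i+1}\big)^n,\qquad(a_{11})^n .
\end{equation}
A vector $z\in\C^4$ is determined modulo $Z$ by the Hermitian matrix $(z_l\bar z_{l'})$ and the powers $z_l^n$. So we regard the record as a point of $\R^{28}$. It is a continuous function on the compact set $\bigcup_i[i-\frac12,i+\frac12]\times L_i/Z$.

The map $(s,a)\mapsto(s,av_0a^{-1})$ embeds this set in $\R\times G/Z$. For if $(s,a)$ and $(s,a')$ have the same image, then $a^{-1}a'$ commutes with $v_0$, and so is circulant. It also has a coordinate vector as an eigenvector, and so is scalar. By the Tietze theorem there is therefore a continuous map
$$d:\calp\times G/Z\to\R^4\times\R^{28}$$
whose first component is $p$, and whose second component is the record of $(s,a)$ whenever the second argument is $av_0a^{-1}$ with $(s,a)$ as above.

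Divide $\{1,\cdots,n\}$ into five {\em runs} of 40 consecutive indices. For each run choose a continuous function $c(s)\in[0,1]$ which vanishes whenever a window of $s$ meets the run. Do this so that, for each $s$, at least three of the five functions equal $1$. Choose a linear injection $I:\R^{32}\to\R^{40}$ whose values have sum zero and first two entries zero. Let $\eta>0$ be small.

Define $w(p,b)\in G$ as follows. On each run, add $\eta\,c(s)\,I(d(p,b))$ to the vector $(\mu_l)$. Form the diagonal matrix with these angles. Then replace its block in a window $\{i,i+1\}$ of $s$ by
\begin{equation}\label{block}
\exp\big(\sqrt{-1}\,(\phi_i+\hat\xi)\big),\qquad\phi_i=\tfrac{\mu_i+\mu_{i+1}}2,\qquad\hat\xi=\chi(s)\xi+(1-\chi(s))\diag(-\tfrac{\Delta_i}2,\tfrac{\Delta_i}2).
\end{equation}
When $\chi(s)=0$ the replacement changes nothing, so $w$ is well defined and continuous.

The eigenvalues of $w$ have continuous arguments
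$$\vartheta_1\le\cdots\le\vartheta_n\le\vartheta_{n+1}=\vartheta_1+2\pi,$$
equal to $\phi_i\mp\|\hat\xi\|$ in the window. They are distinct except that $\vartheta_i=\vartheta_{i+1}$ when $\hat\xi=0$. In that case we call $p$ {\em degenerate}; this is a condition of codimension three. In every case the centralizer of $w$ lies in $L_i$.

The matrix $w(p_*,b)$ is diagonal. For $0\le\sigma\le1$ let $w_\sigma(p_*,b)$ be the diagonal matrix with angles $\sigma\vartheta_1,\cdots,\sigma\vartheta_n$. For other $p$ we define only $w_1=w$.

\begin{lemma}\label{spectrum}
If $\eta$ is small enough, the following holds for all $w=w(p,b)$ and $w'=w_\sigma(p',b')$. No element of $Zw$ is conjugate to $\overline{w'}$ or to an element of $\calu$. If $zw$ is conjugate to $w'$, with $z\in Z$, then
$$z=1,\qquad\sigma=1,\qquad d(p,b)=d(p',b'),\qquad w=w'.$$
\end{lemma}

\begin{proof}
All gaps in the spectrum of $w$ are less than $1$. This disposes of $\calu$ and of the case $\sigma=0$. A conjugacy of $zw$ with $w'$ or $\overline{w'}$ matches the two cyclic sequences of gaps by a rotation or a reflection $\pi$ of $\Z/n$, respectively.

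With at most three exceptions, the $l$th gap of $w$ is $\Delta_l+O(\eta)$. With at most three exceptions, that of $w'$ is $\sigma(\Delta_l+O(\eta))$. Comparing ratios of gaps shows that $\pi$ fixes all but at most six indices. So $\pi$ is the identity, and $\overline{w'}$ is excluded.

Some run has $c(s)=c(s')=1$. Its first internal gap is $\Delta_l$ for $w$ and $\sigma\Delta_l$ for $w'$, so $\sigma=1$. Its remaining internal gaps determine $I(d)$, so $d(p,b)=d(p',b')$. Hence $w=w'$. Finally $z=1$, since $\pi$ is the identity.
\end{proof}

\subsection{The model system}

By a theorem of Thom \cite[Corollary 1.2]{Thom}, some non-trivial word in two letters has $\ell\le1/(3n)$ on all pairs of elements of $U(n)$. By the Tits alternative, $\alpha(\Gamma)$ contains a free group of rank two. Substituting lifts of its generators gives an element $\gamma$ of the first factor of $\Pi$ with
$$\alpha(\gamma)\ne\pm1,\qquad\ell(x(\gamma))\le\tfrac1{3n}\ \text{ for all }x\in\Hom(\Pi,G).$$

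Choose disks $O_0\subset O_1\subset O_2\subset O$ of the same dimension, each in the interior of the next. Identify $O_0$ with $\calp\times D$ for a disk $D$. Extend the projection to a map $p:O\to\calp$ equal to $p_*$ off $O_1$. Let $\sigma:O\to[0,1]$ equal $1$ on $O_1$ and $0$ off $O_2$. Let $\sigma':O\to[0,1]$ equal $1$ on $O_2$ and $0$ near $\partial O$. Let $\Log:G/Z\to\frg$ be a continuous map equal to the logarithm on $\calu$. On $K_0$ define
\begin{align*}
u_*(x,b)&=w_{\sigma(x)}(p(x),b)\,\exp\big(\sigma'(x)\Log b\big),\\
f(x)&=\exp\big(\sigma'(x)\log(x(\gamma)^{-1}v_0)\big).
\end{align*}
Both maps are admissible: first contract $p$ linearly to $p_*$, and then scale $\sigma$ and $\sigma'$ to zero. Extend them as above, and put
$$v_*(x)=x(\gamma)f(x).$$
Then $v_*$ takes all its values in $\calu$, and equals $v_0$ on $O_2$.

By Proposition \ref{approx}, $u_*$ is a uniform limit of words in $\mathcal N$. Setting $b=1$ in approximations to $f$ shows that $v_*$ is a uniform limit of words in $\Pi$. So it suffices to prove the two assertions of Theorem \ref{wordthm} for $S_*=S(u_*,v_*)$.

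\begin{lemma}\label{nocross}
$S_*$ has no crossed point.
\end{lemma}

\begin{proof}
At a crossed point no $x_j$ has dense image, so $u_*=1$ and $v_*(x_j)=x_j(\gamma)$. Also $x_2(\gamma)=1$, and the centralizer of $x_2(\Pi)$ in $SU(2)$ is $\pm1$. The conditions for $j=2$ give $b_2=\pm1$ and $tb_3=\pm1$. Those for $j=1$ give $tb_2=1$. Hence $b_0=\pm1$. But $b_0=x_0(\gamma)$ is conjugate to $\alpha(\gamma)$.
\end{proof}

Let $C^\circ=G\cdot\operatorname{int}O_0$. This is an open subset of $C$, identified with $G/Z\times\operatorname{int}\calp\times\operatorname{int}D$.

\begin{lemma}\label{factor}
Consider a point of $S_*$ with $x_2\in C^\circ$, and let $p=(s,\xi)$ be the coordinate of $x_2$ in $\calp$. There are a matrix $w=w(p,b)$ and matrices $a_0,a_1,a_2\in G$ commuting with $w$ such that
$$a_0a_1a_2=w,$$
and the three pairs $(s,a_j)$ have the same record. The matrix $w$ and the classes of the $a_j$ modulo $Z$ depend continuously on the point.
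\end{lemma}

\begin{proof}
Since $x_2$ has dense image, all six elements (\ref{system}) lie in $Z$. In particular $b_0,\cdots,b_3\in Z\calu$. Fix $j$. If $x_j=\varphi_j(y_j)$ with $\varphi_j\in\Aut(G)$ and $y_j\in O_2$, then
$$t\in Z\cdot\varphi_j\big(w_{\sigma(y_j)}(p(y_j),\varphi_j^{-1}b_{j+1})\big).$$
Otherwise $t\in Z\calu$. For $j=2$ the first case holds, with $\varphi_2$ inner and $\sigma(y_2)=1$.

By Lemma \ref{spectrum}, the first case holds for all three $j$, with $\sigma(y_j)=1$ and with $\varphi_j$ equal to conjugation by some $g_j\in G$. Moreover the three vectors $d(p(y_j),g_j^{-1}b_{j+1}g_j)$ are equal. They give a single matrix $w$, with $t\in Zg_jwg_j^{-1}$ for each $j$.

Put $g_3=g_0w\in Ztg_0$, and $a_j=g_j^{-1}g_{j+1}$. Then $a_0a_1a_2=w$. Each $a_j$ commutes with $w$ modulo $Z$, and hence commutes with $w$ by Lemma \ref{spectrum}. We have $b_j\in Zg_jv_0g_j^{-1}$ for $j=0,1,2$. The same holds for $j=3$, because $b_3=tb_0t^{-1}$. Thus
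$$g_j^{-1}b_{j+1}g_j\in Za_jv_0a_j^{-1},\qquad j=0,1,2,$$
and the equality of the three vectors says that the records agree. Continuity holds because $x_j$ determines $g_j$ continuously modulo $Z$.
\end{proof}

\subsection{Divisibility}

The next proposition completes the proof of Theorem \ref{wordthm}.

\begin{prop}
The class $x_2^*[C]\in\check H^*(S_*)$ is divisible by $3$.
\end{prop}

\begin{proof}
Let $\Omega\subset C^\circ$ be connected and open, and let $A$ be open and closed in $x_2^{-1}(\Omega)$. Pull back the orientation class in $H^*_c(\Omega)$ by the proper map $A\to\Omega$, and extend by zero. Call the result $[A]\in\check H^*(S_*)$. It is additive in $A$, and is unchanged by restricting to a smaller connected open set. Also $[x_2^{-1}(\Omega)]=x_2^*[C]$.

Suppose $p$ is not degenerate. Then $a_j$ acts on the $l$th eigenline of $w$ by a scalar $\lambda_{j,l}$, and $\lambda_{0,l}\lambda_{1,l}\lambda_{2,l}=e^{\sqrt{-1}\vartheta_l}$. Define continuous functions
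$$\zeta_l=(\lambda_{0,l})^n\,e^{-\sqrt{-1}\,n\vartheta_l/3},\qquad l=1,\cdots,n+1 .$$
Wherever $(\lambda_{j,l})^n$ is independent of $j$, we have $\zeta_l^3=1$. Note that
\begin{equation}\label{shift}
\zeta_{n+1}=e^{-2\pi\sqrt{-1}\,n/3}\,\zeta_1 .
\end{equation}

Let $\Omega_1=\Omega_{n+1}$ be the part of $C^\circ$ where $p$ is not degenerate. For $2\le l\le n$, let $\Omega_l\subset\Omega_1$ be the part where $l-\frac32<s<l+\frac12$. These sets are connected.

We claim that $\zeta_l^3=1$ over $\Omega_l$. If $\chi(s)\ne0$ and $l$ is in the window, this follows from the first entry of the record (\ref{record}). If $s=l-\frac12$, it follows from the second. In the remaining cases $l\equiv1$ mod $n$ and the eigenline is the first coordinate axis, so it follows from the third.

For each cube root of unity $\zeta$ we thus obtain a class
$$\omega_l(\zeta)=\big[\,x_2^{-1}(\Omega_l)\cap\{\zeta_l=\zeta\}\,\big],\qquad\text{with}\qquad\sum_\zeta\omega_l(\zeta)=x_2^*[C].$$
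We will show that
\begin{equation}\label{wall}
\omega_i(\zeta)=\omega_{i+1}(\zeta),\qquad i=1,\cdots,n .
\end{equation}
Since $3\nmid n$, Equations (\ref{shift}) and (\ref{wall}) imply that $\omega_1(\zeta)$ is independent of $\zeta$. Then $x_2^*[C]=3\omega_1(1)$.

To prove (\ref{wall}), work over the set $\Omega\subset C^\circ$ where $|s-i|<r$ and $\|\xi\|<r$, for a small $r$. There $\chi=1$ and $\hat\xi=\xi$. The blocks of the $a_j$ agree modulo $Z$, and their product is the block (\ref{block}). So for each eigenvalue $\lambda$ of the block of $a_0$, the number $\lambda^ne^{-\sqrt{-1}\,n\phi_i/3}$ lies within $nr/3$ of a cube root of unity. Call that root the {\em label} of $\lambda$. The unordered pair of labels is locally constant on $x_2^{-1}(\Omega)$, including the part where $\xi=0$. It equals $\{\zeta_i,\zeta_{i+1}\}$ where $\xi\ne0$.

Both sides of (\ref{wall}) may be computed over $\Omega\setminus\{\xi=0\}$. The part of $S_*$ with labels $\{\zeta,\zeta\}$ contributes equally to them. Let $A\subset x_2^{-1}(\Omega)$ be the part with labels $\{\zeta,\zeta'\}$, where $\zeta'\ne\zeta$. On $A$ the eigenline with label $\zeta$ varies continuously. Let $e\in S^2$ be the traceless Hermitian involution which fixes this line. Since $a_0$ commutes with $w$, we have $\xi=\nu e$ for a continuous real function $\nu$. Where $\nu>0$ we have $\zeta_{i+1}=\zeta$, and where $\nu<0$ we have $\zeta_i=\zeta$.

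Let $\widetilde\Omega$ be obtained from $\Omega$ by replacing the ball $\{\|\xi\|<r\}$ with $S^2\times(-r,r)$. Then $A\to\Omega$ factors through a proper map $A\to\widetilde\Omega$. The map $(e,\nu)\mapsto\nu e$ has Jacobian $\nu^2$. So the two halves $\nu>0$ and $\nu<0$ of the connected manifold $\widetilde\Omega$ each map diffeomorphically to $\Omega\setminus\{\xi=0\}$, with the same orientation. The contributions of $A$ to the two sides of (\ref{wall}) are therefore both equal to the pullback of the orientation class of $\widetilde\Omega$. This proves (\ref{wall}).
\end{proof}

\section{Twisted double examples}\label{examples}

Let $\widetilde F\to F$ be a 3-fold cyclic unbranched cover of a closed genus two surface, with deck transformation $\tau$. Thus $\widetilde F$ has genus four. If $P$ is a compact connected 3-manifold with $\partial P=\widetilde F$, call $P\cup_\tau-P$ a {\em twisted double}.

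\begin{prop}\label{ball}
If a twisted double $Y$ is an integer homology sphere, then it bounds a 4-manifold $W$ with $H_1(W)\cong H_2(W)\cong\Z/3$ and $H_3(W)=0$.
\end{prop}

\begin{proof}
Let $\Z/3$ act on $\widetilde F\times D^2$ by $\tau$ and a rotation of order three. The quotient is a disk bundle over $F$ whose boundary is the mapping torus of $\tau$. Attach $P\times[0,1]$ to it by identifying $\partial P\times[0,1]$ with a neighborhood of a fiber of this mapping torus. The result $W$ has boundary $Y$, and its Euler characteristic is
$$\chi(P)+\chi(F)-\chi(\widetilde F)=-3-2+6=1 .$$
By Mayer-Vietoris, the cokernel of $H_1(P)\to H_1(W)$ is that of $H_1(\widetilde F)\to H_1(F)$, which is $\Z/3$. The first map factors through $H_1(Y)=0$, so $H_1(W)=\Z/3$. Duality gives $H_3(W)=0$, and then $b_2(W)=0$. Finally $H_2(W)\cong H^2(W)\cong\Z/3$.
\end{proof}

We now realize the equations (\ref{system}) geometrically.

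\begin{prop}\label{realize}
Let $u\in\Pi*\langle b\rangle$ and $v\in\Pi$ be words, with $b$ having exponent sum zero in $u$. There is a twisted double $Y$ which is an integer homology sphere, and a connected negative definite 4-manifold $V$ with
$$H_1(V)=0,\qquad\partial V=-\Sigma_1\sqcup-\Sigma_2\sqcup\Sigma_3\sqcup\Sigma_4\sqcup Y,$$
such that $\Hom(\pi_1V,G)=S(u,v)$. Here $x_0$ is the restriction to $\Sigma_1,\Sigma_2$, and $x_2$ is the restriction to $\Sigma_3,\Sigma_4$.
\end{prop}

\begin{proof}
Let $H$ be a genus two handlebody with $\pi_1H=\langle a,b\rangle$. Let $\widetilde H$ be the cyclic cover given by $a\mapsto1$, $b\mapsto0$ in $\Z/3$, with deck transformation $\tau$. Its group is free on $t=a^3$ and the elements $b_j=a^jba^{-j}$, $j=0,1,2$. Conjugation by $a$, which we also denote by $\tau$, fixes $t$ and takes $b_j$ to $b_{j+1}$, where $b_3=tb_0t^{-1}$.

Let $B_0,B_1,B_2$ be the lifts of a ball in the interior of $H$, with $\tau B_j=B_{j+1}$. For $J\subset\{0,1,2\}$, let $P_J$ be the connected sum of $\widetilde H$ with a copy of $\Sigma\#\Sigma$ at each $B_j$, $j\in J$. Write $\Pi_j$ for the group of the summand at $B_j$. Choose base paths so that $\tau\Pi_0=\Pi_1$ and $\tau\Pi_1=\Pi_2$. The deck transformation induces a diffeomorphism $\tau:P_{01}\to P_{12}$.

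Start with $P_1\times[0,1]$. Form its boundary connected sum with two copies of $\Sigma\times[0,1]$ in $B_0\times0$, and with two more in $B_2\times1$. Do this so that the bottom face becomes $P_{01}$ and the top face becomes $P_{12}$. Call the result $V_1$. Then
$$\pi_1V_1=\langle t,b_0,b_1,b_2\rangle*\Pi_0*\Pi_1*\Pi_2,\qquad H_2(V_1)=0 .$$
One boundary component is the twisted double of $P_{01}$. There are four others. Two copies of $\Sigma$ carry $\Pi_0$, and two with the opposite orientation carry $\Pi_2$. Orient $V_1$ so that these are $-\Sigma_1,-\Sigma_2$ and $\Sigma_3,\Sigma_4$ respectively.

Notice that surgery on a framed link in the bottom face, together with surgery on its image under $\tau$ in the top face, produces another twisted double. We do this twice.

First choose a framed link $L\subset P_0$, missing $B_1$ and $B_2$, whose two components represent
$$r_1=t\,b_1\,u(\Pi_0,b_1)^{-1},\qquad r_2=b_0\,v(\Pi_0)^{-1}.$$
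Then $\tau L\subset P_1$ misses $B_0$ and $B_2$. By general position we may assume that $L$ and $\tau L$ are disjoint in $P_{01}$. Attach 2-handles to $V_1$ along $L\times0$ and $\tau L\times1$ to obtain $V_2$. The attaching circles have homology classes
$$t+b_1,\qquad b_0,\qquad t+b_2,\qquad b_1,$$
which form a basis of $H_1(V_1)$. So $H_1(V_2)=H_2(V_2)=0$, and the new twisted double $Y'$ is a homology sphere.

Next, for each $i=1,2$ and each $g$ in a finite generating set of $\Pi_1$, take two oppositely oriented framed push-offs of the $i$th component of $\tau L$. Join them by a band, chosen so that the resulting knot represents $[\tau r_i,g]$. Take all the push-offs and bands to be disjoint, and to miss $L$, $\tau L$, $B_0$ and $B_2$. This gives a link $L'\subset P_1$, which has two useful properties.

\begin{enumerate}
\item The components of $L'\times0$ bound disjoint embedded disks in $V_2$. To construct them, run up through $P_1\times[0,1]$, undo the bands by saddle moves, and cap off with parallel copies of the cores of the handles attached along $\tau L\times1$.
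\item Each component of $L'$ bounds a punctured torus in $P_{01}\setminus L$. It consists of the band and the annulus between the two push-offs.
\end{enumerate}

By (1), the components of $L'\times0$ have zero linking numbers in $Y'$, and the disks induce the zero framings. By (2), they have zero linking numbers with all curves in the top face, and their own framings and linking numbers can be computed inside the bottom face. The map $\tau$ between the two faces reverses the orientation of $Y'$. Hence all linking numbers in $(L'\times0)\cup(\tau L'\times1)$ vanish, and $\tau$ carries the framing $+1$ to the framing $-1$.

Attach 2-handles to $V_2$ along $L'\times0$ with framing $+1$, and along $\tau L'\times1$ with framing $-1$. The new boundary component $Y$ is a twisted double and a homology sphere. The intersection form is diagonal. By (1), its generators of square $+1$ are represented by disjoint embedded spheres. Blow these down to obtain a negative definite manifold $V$.

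Blowing down does not change the fundamental group. So $\pi_1V$ is the quotient of $\pi_1V_1$ by the elements $r_i$ and $\tau r_i$, and by the commutators of the $\tau^2r_i$ with generators of $\Pi_2$. The images of the $\tau^jr_i$ under a representation are the elements (\ref{system}). This proves the proposition.
\end{proof}

It remains to assemble the pieces. Linear independence is obtained, as in \cite{Furuta,HK}, by making the charge smaller than that available on the earlier members of the family.

\begin{proof}[Proof of Theorem 1]
For each prime $q\ge11$ with $q\equiv5$ mod $6$, apply Proposition \ref{realize} to the words of Theorem \ref{wordthm}. This gives manifolds $Y(q)$ and $V(q)$. Choose such primes $q_1,q_2,\cdots$ inductively so that
$$\tfrac1{6q_m}<\mu(Y(q_j))\qquad\text{for all }j<m .$$
Put $Y_m=Y(q_m)$. By Proposition \ref{ball}, each $Y_m$ bounds a rational ball with the stated homology.

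Each $Y_m$ also bounds a negative definite manifold $\widehat V_m$ with $H_1=0$. To build it, drill out of $V(q_m)$ an arc from $\Sigma_1$ to $\Sigma_3$ and an arc from $\Sigma_2$ to $\Sigma_4$. Then fill the two resulting copies of $\Sigma\#-\Sigma$ with homology balls.

Suppose that $\sum_{j\le m}c_j[Y_j]=0$ in $\Theta^3_\Z$, with $c_m\ne0$. We may assume $c_m>0$. Then there is a punctured integer homology ball $B$ with boundary $-\bigsqcup_jc_jY_j$. Glue $V(q_m)$ to $B$ along one copy of $Y_m$, and glue $\widehat V_m$ along each of the other copies. The resulting manifold $U$ satisfies the standing assumption of Section \ref{degree}, with $q=q_m$. The $T_i$ are the copies of $\pm Y_j$ with $j<m$.

A crossed representation of $\pi_1U$ would restrict to a crossed point of $S(u,v)$. By Theorem \ref{wordthm}(1) there is none, so Theorem \ref{degreeone} gives $d_{100}=\pm1$.

On the other hand, $H_1(U)=0$, so every unitary representation of $\pi_1U$ has determinant one. Restriction to $V(q_m)$ therefore factors $\res$ as
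$$R_{100}\longrightarrow S(u,v)\xrightarrow{\ x_2\ }\Hom(\Pi,G).$$
By Theorem \ref{wordthm}(2) and (\ref{divides}), $d_{100}$ is divisible by $3$. This contradiction shows that the $Y_m$ are linearly independent.
\end{proof}

\end{document}
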